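# Well-posedness, stability and instability of moving contact lines in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct solutions of the three-dimensional Navier–Stokes equations with a free surface, surface tension, Navier slip and a dynamic contact angle. The container is an arbitrary smooth domain, and all contact angles in $(0,\pi)$ are allowed. Smooth data of any size that satisfy the contact-line law have a unique local solution. Near any normally stable capillary equilibrium, solutions are global and converge exponentially to an equilibrium. An equilibrium whose second variation has a negative direction is nonlinearly unstable. In particular, capillary surfaces in vertical vessels are asymptotically stable, and so is every sessile drop, up to translation.

## 1. The problem and the results

### 1.1 The model

Let $\mathcal C\subset\mathbb R^3$ be a smooth domain, the container. The liquid occupies a bounded connected open set $\Omega(t)\subset\mathcal C$. Its boundary consists of the free surface $\Sigma(t)$ and the wetted wall $S(t)\subset\partial\mathcal C$. They meet along the contact line $\Gamma(t)$ at an angle $\theta\in(0,\pi)$, measured through the liquid.

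Let $n$ be the outer normal and $\mathcal H=\operatorname{div}_\Sigma n$. Let $m$ be the unit normal of $\Gamma(t)$ within the wall, pointing out of $S(t)$. Put $\mathbb Du=\frac12(\nabla u+\nabla u^T)$ and $\mathbb T=2\mu\mathbb Du-p\,\mathrm{Id}$. The model of Ren–E [RE] and Guo–Tice [GT1, GT2] is

$$
\begin{aligned}
&\partial_tu+u\cdot\nabla u=\operatorname{div}\mathbb T,\qquad \operatorname{div}u=0&&\text{in }\Omega(t),\\
&\mathbb Tn=-(\sigma\mathcal H+G)n,\qquad \text{normal speed}=u\cdot n&&\text{on }\Sigma(t),\\
&u\cdot n=0,\qquad (\mathbb Tn)_{\tan}+\beta u=0&&\text{on }S(t),\\
&\mathcal W(x,m,u\cdot m)=\sigma(\cos\theta_e-\cos\theta)&&\text{on }\Gamma(t).
\end{aligned}\tag{1}
$$

Here $\mu,\sigma,\beta>0$. The potential $G(x)$, which has been absorbed into the pressure, and the Young angle $\theta_e(x)$ are smooth. The function $\mathcal W$ is smooth, has positive derivative in its last argument, and vanishes when that argument is zero. It need only be defined near the values that occur. We call the last equation the *contact law*.

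An *equilibrium* has $u=0$, $\sigma\mathcal H+G$ constant on $\Sigma$, and $\theta=\theta_e$. It is a critical point, at fixed volume, of
$$\mathcal F(\Omega)=\sigma|\Sigma|-\sigma\int_S\cos\theta_e+\int_\Omega G .$$

### 1.2 Previous results

The existence results for (1) known to me are all two-dimensional and near equilibrium. For vessels they are due to Guo and Tice [GT1, GT2], Zheng and Tice [ZT], and Guo, Tice, Wu, Yang and Zheng [GTWYZ]. For drops see Tice and Wu [TW] and Yang [Y1].

In three dimensions the best result is that of Guo, Tice and Yang [GTY]. They prove an a priori decay estimate for sufficiently regular small solutions in a vessel with vertical walls, and leave the construction of solutions open. Yang [Y2] determines the kernel of the second variation of a three-dimensional sessile drop, under a pressure–volume nondegeneracy hypothesis.

For models with a *fixed* angle there are three-dimensional results at $90^\circ$ [Wi, Wa], and a two-dimensional Stokes result for small angles and small data [GKLMS]. One cannot expect solutions of (1) to be smooth up to the contact line [FKB].

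### 1.3 Coordinates and spaces

A *configuration* is a domain $\Omega$ as above whose free surface $\Sigma$ is smooth, compact and transversal to the wall, with boundary $\Gamma\ne\emptyset$. Flow $\Sigma$ along a field transversal to $\Sigma$ and tangent to the wall, and reparametrize the flow lines by volume. This gives collar coordinates $(y,z)\in\Sigma\times(-z_0,z_0)$. In them the liquid is $\{z<0\}$, the wall is $\{y\in\Gamma\}$, and the volume element is $dA(y)\,dz$. In particular $\partial_z\cdot n=1$ on $\Sigma$.

Let $\Omega_\eta$ be the domain with free surface $z=\eta(y)$. Its volume is $|\Omega|+\int_\Sigma\eta$. It is the image of $\Omega$ under $\Phi_\eta(y,z)=(y,z+E\eta(y,z))$, where $E$ is the extension operator of Lemma 2.

A vector field is *admissible* if it is divergence free and tangent to the wall. We write $\gamma v=v\cdot n|_\Sigma$. Let $U$ be a smooth admissible field on a neighbourhood of $\overline\Omega$ in $\overline{\mathcal C}$, with flow $\Psi_t$. Our unknown is $\mathbf x=(v,\eta)$, defined by
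$$
\Phi=\Psi_t\circ\Phi_{\eta(t)},\qquad \Omega(t)=\Phi(\Omega),\qquad u\circ\Phi=U\circ\Phi+Mv,\tag{2}
$$
where $J=\det D\Phi$ and $M=J^{-1}D\Phi$. Near an equilibrium we take $U=0$.

For $\mathcal O\in\{\Omega,\Sigma,S,\Gamma\}$ and $r\ge0$, let $H^r(\mathcal O)$ be the usual Sobolev space, with norm $\|\cdot\|_r$. Let $H^{-r}(\mathcal O)$ be its dual, a space of distributions supported in $\overline{\mathcal O}$. A *tangent field* is a smooth vector field on $\overline{\mathcal O}$ that is tangent to every boundary face. The space $H^r_k(\mathcal O)$ consists of those $f$ that remain in $H^r$ after up to $k$ tangent fields are applied. It is normed using a finite generating set of such fields.

Fix an integer $k\ge2$ and $\delta\in(0,\frac12)$. Let $s=\min(s_0,\delta/6)$, where $s_0>0$ is given by Lemma 3. On a time interval $I$ put
$$
\mathbb H^r(\mathcal O)=H^{\frac12+2s}(I;H^r_k)\cap H^{\frac12+s}(I;H^{r+s}_k),\qquad \mathbb L(\mathcal O)=H^{2s}(I;H^0_k).
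$$
The solution space $\mathbb X(I)$ consists of the pairs with $v$ admissible, $\partial_t\eta=\gamma v$, and
$$
v\in\mathbb H^1(\Omega)\cap H^{1+2s}(I;H^0_k),\qquad
\eta\in\mathbb H^{3/2}(\Sigma)\cap H^{1+2s}(I;H^1_k),\qquad
\gamma v|_\Gamma\in\mathbb H^0(\Gamma).
$$
In $\mathbb X_\alpha(I)$ these norms are taken of $e^{-\alpha t}\mathbf x$.

A *solution* is an element of $\mathbb X(I)$ for which each $\Phi(t)$ is a $C^1$ diffeomorphism and the weak form (6) holds. By Proposition 4 it is a strong solution of (1).

The data space is
$$\mathbb I=\{\mathbf d=(v_0,\eta_0)\in H^{1+\delta}_k(\Omega)\times H^{3/2+\delta}_k(\Sigma):\ v_0\text{ admissible}\}.$$
For $k=2$ it contains all pairs in $H^4\times H^4$ with $v_0$ admissible. A datum is *compatible* if it satisfies the contact law. This condition is necessary, and it is the only compatibility condition we impose. It just prescribes $\gamma v_0|_\Gamma$ in terms of $\eta_0$.

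### 1.4 New results

**Theorem A (large data).** *Let $\Omega$ be any configuration, and let $u_0\in C^\infty(\overline\Omega)$ be any admissible field for which the contact law holds. Let $U$ be an admissible extension of $u_0$. For some $T>0$ there is a solution on $(0,T)$ with $\Omega(0)=\Omega$ and $u(0)=u_0$. It is unique in $\mathbb X(0,T')$ for every $T'\le T$.*

*The same holds, with the same $T$, for all compatible data near $0$ in $\mathbb I$. The solution is a Lipschitz function of the data.*

An extension $U$ always exists. Extend the $y$-component $U'$ in the variable $z$, and then solve $\partial_zU^z=-\operatorname{div}_yU'$.

Let $b$ be the Hessian of $\eta\mapsto\mathcal F(\Omega_\eta)$ at $0$. At an equilibrium we consider $b$ on $H^1_\diamond(\Sigma)$, where $\diamond$ denotes mean zero. Its kernel $N$ is finite dimensional and consists of smooth functions.

Following the terminology of [PSZ], the equilibrium is *normally stable* if $b\ge0$ and there is a family of equilibria $\Omega_{\eta_\xi}$ with $\eta_\xi=\xi+O(|\xi|^2)$. Here $\eta_\xi\in C^\infty_\diamond(\Sigma)$ must depend smoothly on small $\xi\in N$. This includes the case in which $b$ is positive definite.

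**Theorem B (global existence and stability).** *Let $\Omega$ be a normally stable equilibrium. There are $\varepsilon,\omega,C>0$ with the following property. Every compatible $\mathbf d\in\mathbb I$ with $\int\eta_0=0$ and $\|\mathbf d\|_{\mathbb I}<\varepsilon$ has a global solution, unique in $\mathbb X(0,T)$ for every $T$. For some $\xi\in N$,*
$$|\xi|+\|\mathbf x-(0,\eta_\xi)\|_{\mathbb X_{-\omega}(0,\infty)}\le C\|\mathbf d\|_{\mathbb I}.$$
*In particular, $\|u(t)\|_{L^\infty}+\|\eta(t)-\eta_\xi\|_{C^1}\le Ce^{-\omega t}\|\mathbf d\|_{\mathbb I}$.*

**Theorem C (instability).** *Let $\Omega$ be an equilibrium with $b(\varphi,\varphi)<0$ for some $\varphi\in H^1_\diamond$. There is a solution on $(-\infty,0)$, with volume $|\Omega|$ and $\eta(0)\neq0$, that tends to $0$ exponentially in $H^{1+s}_k\times H^{3/2+s}_k$ as $t\to-\infty$. Hence $\Omega$ is nonlinearly unstable.*

**Corollary D.** *Let $G=gx_3$ with $g\ge0$, and let $\theta_e\in(0,\pi)$ be constant. Theorem B applies to:*

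1. *every capillary graph in a vessel whose walls are vertical near the surface, as in [GTY], with $N=0$;*
2. *the sessile drop of any volume on a horizontal plane. The limits are its horizontal translates.*

Part 1 gives the global existence and asymptotic stability left open in [GTY], in our function spaces rather than theirs. Part 2 also removes the nondegeneracy hypothesis of [Y2]. Uniqueness is asserted in the class $\mathbb X$ attached to the coordinates (2). We do not prove a continuation criterion for large solutions.

The proof does not use the estimates of [GTY] or any corner exponents. Its core is a resolvent estimate without loss of derivatives (Section 4), after which the implicit function theorem applies. The use of the Piola and Laplace transforms goes back to Beale [Be].

## 2. Tools

Let $d=\dim\mathcal O-1$. Locally $\mathcal O$ has coordinates $(x,\tau)\in\mathbb R^d\times\mathbb R$ in which it is given by $x_i>0$ for some of the indices $i$. The tangent fields are generated by $\partial_\tau$, by $x_i\partial_i$ for those indices, and by $\partial_i$ for the others. On $\Gamma$, $\tau$ denotes arclength.

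In such charts we extend functions by higher-order reflections, which commute with these fields. Elements of the negative spaces are already distributions on the whole chart.

The flow of a tangent field $Z$ preserves $\mathcal O$ and its faces. Moreover, $Zf\in H^r$ exactly when the difference quotients of $f$ along the flow are bounded in $H^r$. Hence derivatives, traces and their adjoints keep their usual mapping properties when the subscript $k$ is added.

**Lemma 1 (products).**

*(a) Let $0<e<\frac12$. Then $H^{d/2+e}_k(\mathcal O)$ embeds in $C(\overline{\mathcal O})$ and multiplies $H^r_k$ for $|r|\le d/2+e$. Composition with smooth functions is a smooth map on this algebra.*

*(b) Suppose $e^{\alpha t}$ is bounded on $I$. Let $\mathbb A(\mathcal O)=H^{d/2+s}_k+e^{\alpha t}\mathbb H^{d/2}$, where the first summand is independent of time. Then $\mathbb A$ is an algebra on which composition with smooth functions is smooth. It multiplies $\mathbb L$, and $\mathbb H^r$ for $r\in\{0,\pm d/2\}$.*

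*Proof.* Suppose $r_1+r_2+r_3>d/2$ and $r_i+r_j\ge0$ for $i\ne j$. On $\mathbb R^d\times\mathbb R$ we have
$$\Big|\int f_1f_2f_3\Big|\lesssim\|f_1\|_{r_1}\|f_2\|_{r_2}\big(\|f_3\|_{r_3}+\|\partial_\tau f_3\|_{r_3}\big).\tag{3}$$
To see this, assume the Fourier transforms are nonnegative. Of three frequencies with sum zero, the two largest are comparable. So all $r_1+r_2+r_3$ derivatives can be moved to the factor of lowest frequency, which then lies in $L^2_\tau L^\infty_x$. The extra $\partial_\tau$ gives an $L^\infty_\tau$ bound on the third factor. Hölder's inequality gives (3).

When at most $k$ tangent fields fall on a product, one factor receives fewer than $k$ of them and can take an extra $\partial_\tau$. Thus (3) gives the products in (a), and also
$$H^{d/2}_k\cdot H^{r+e}_k\subset H^r_k\qquad(r=0,\pm d/2).\tag{4}$$
The embedding follows from $H^1_\tau H^{d/2+e}_x\subset C$.

Let $f\in H^r_k$ with $r=d/2+e$, and let $\phi$ be smooth. The tangent derivatives of $f$ of order less than $k$ lie in $H^r\cap L^\infty$. This space is an algebra stable under smooth functions, so $\phi(f)$ and $\phi'(f)$ lie in $H^r_{k-1}\subset H^r_1$. At order $k$ the only new term is $\phi'(f)Z_1\cdots Z_kf$, which lies in $H^r$ by (3). Composition is therefore bounded on bounded sets. Taylor's formula in the algebra shows that it is smooth.

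For (b), use the Slobodeckij norms in time and the embedding $\mathbb H^r\subset C_b(I;H^{r+s}_k)$. A time difference $\Delta_\epsilon$ satisfies
$$\Delta_\epsilon(f_1f_2)=f_1(\cdot+\epsilon)\Delta_\epsilon f_2+(\Delta_\epsilon f_1)f_2,\qquad
\Delta_\epsilon\phi(f)=\Delta_\epsilon f\int_0^1\phi'(f+\varsigma\Delta_\epsilon f)\,d\varsigma .$$
These are bounded by (a) and (4). The action on $\mathbb L$ is the one-dimensional product rule $H^{1/2+s}\cdot H^{2s}\subset H^{2s}$. Weights pass through products. If $f_\infty$ is independent of time, then $\phi(f_\infty+f)-\phi(f_\infty)=f\int_0^1\phi'(f_\infty+\varsigma f)\,d\varsigma$ carries the weight of $f$. Smoothness follows as before. ∎

**Lemma 2.** *The following bounded linear constructions exist for all $k\ge0$.*

*(a) An extension $E:H^r_k(\Sigma)\to H^{r+1/2}_k(\Omega)$ for $0\le r\le2$, supported in the collar.*

*(b) A lifting $R:H^r_{k,\diamond}(\Sigma)\to H^{r+1/2}_k(\Omega)$ for $0\le r\le1$, with $R\varphi$ admissible and $\gamma R\varphi=\varphi$.*

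*(c) Decompositions $\varphi=\sum_{j\ge0}\varphi_j$ of $\varphi\in H^{1/2+\delta}_{k,\diamond}(\Sigma)$ and $\phi=\sum_{j\ge0}\phi_j$ of $\phi\in H^{\delta-1}_k(\Omega)$, with $\int\varphi_j=0$ and*
$$\|\varphi_j\|_{H^r_k}\lesssim2^{j(r-\frac12-\delta)}\|\varphi\|\quad(0\le r\le2),\qquad
\|\phi_j\|_{H^r_k}\lesssim2^{j(r+1-\delta)}\|\phi\|\quad(-1\le r\le0).$$

*Proof.* We work in charts, with a partition of unity. Let $\varrho$ be a mollifier and $\varrho_\epsilon$ its $L^1$-normalized dilation. Then
$$[x_i\partial_i,\ \varrho_\epsilon*]=(\partial_i(x_i\varrho))_\epsilon*,\qquad \epsilon\partial_\epsilon\varrho_\epsilon=-(\operatorname{div}(x\varrho))_\epsilon .$$
Commuting with tangent fields thus only replaces $\varrho$ by kernels of mean zero. The usual Plancherel bounds for convolutions therefore hold for all $k$.

(a) Reflect $\eta$ across $\Gamma$, convolve with $\varrho_{|z|}$, and cut off in $z$.

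(b) This is a variant of the lifting in [GTY, Appendix A]. If $\Sigma$ is disconnected, first subtract the fluxes of finitely many smooth solenoidal fields carried by tubes joining its components. We may then assume that $\varphi$ has mean zero on each component.

Solve $\Delta_\Sigma q=\varphi$ with Neumann condition and put $\psi=\nabla q$. Elliptic regularity on $\Sigma$, applied inductively to tangent derivatives, gives $\psi\in H^{r+1}_k$. Extend the components of $\psi$ as in (a), using odd reflection for the component normal to $\Gamma$ and a radial kernel. The extension $\bar\psi\in H^{r+3/2}_k$ is tangent to the wall. Set $R\varphi=(-\partial_z\bar\psi,\operatorname{div}_y\bar\psi)$.

(c) Convolve with $\varrho_1$ and with the kernels $\varrho_{2^{-j}}-\varrho_{2^{1-j}}$. For $\varphi$, reflect first and subtract the means afterwards. For $\phi$, take $\varrho$ supported in $\{x_i>0\}$, so that supports stay in $\overline\Omega$. ∎

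Define
$$a(v,w)=2\mu(\mathbb Dv,\mathbb Dw)_\Omega+\beta(v,w)_S.$$
It is coercive on $H^1$ by Korn's inequality, since a rigid motion vanishing on $S$ is zero. For $r\in\{0\}\cup(\frac12,\frac32)$, let $K^r$ be the space of divergence-free fields in $H^r(\Omega)$ with zero normal trace on all of $\partial\Omega$.

We use two published results.

* **Bogovskiĭ's operator [GHH].** On a bounded Lipschitz domain there is a right inverse $\mathcal B$ of the divergence, on data of mean zero, that is bounded $(H^1)^*\to L^2$, $L^2\to H^1_0$ and $H^1_0\to H^2_0$.
* **Šneĭberg's theorem [Sn].** Let an operator be bounded between two Banach couples. The parameters in $(0,1)$ at which it is an isomorphism of the complex interpolation spaces form an open set.

**Lemma 3.** *The spaces $K^r$ form a complex interpolation scale. There is $s_0>0$ such that $a:K^{1+r}\to(K^{1-r})^*$ is an isomorphism for $|r|\le s_0$.*

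*Proof.* Let $T^0=L^2$. For $r\in(\frac12,\frac32)$ let $T^r$ consist of the $H^r$ fields tangent to both faces. In a chart, tangency to $\{x_i=0\}$ means that $v_i=0$ there. Reflect $v_i$ oddly and the other components evenly across that face. This exhibits $T^r$ as a retract of a product of spaces $H^r(\mathbb R^3)$, by maps independent of $r$.

The map $v\mapsto v-\mathcal B\operatorname{div}(1_\Omega v)$ is a bounded projection of $T^r$ onto $K^r$, again independent of $r$. This proves the first claim.

The form $a$ is bounded on $K^{1+r}\times K^{1-r}$ for $|r|\le\frac14$. It is an isomorphism at $r=0$ by Lax–Milgram. Now apply Šneĭberg's theorem. ∎

## 3. The equation on the fixed domain

The Piola map $w\mapsto W=(Mw)\circ\Phi^{-1}$ preserves fluxes, and hence admissibility. Put $X=M\partial_z=(D\Psi_t\,\partial_z)\circ\Phi_\eta$. Then
$$u\circ\Phi-\partial_t\Phi=M\big(v-(E\partial_t\eta)\,\partial_z\big).\tag{5}$$
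So the kinematic condition is exactly the linear equation $\partial_t\eta=\gamma v$.

On $\Gamma$, the field $w-(\gamma w)\partial_z$ is tangent to $\Gamma$ when $w$ is admissible. Therefore $W\cdot m=(X\cdot m)\gamma w$, and $X\cdot m>0$.

In the collar coordinates,
$$\mathcal F(\Psi_t\Omega_\eta)=\int_\Sigma\ell(t,y,\eta,\nabla\eta)+\int_\Gamma\ell_0(t,y,\eta)+c(t),$$
with $\ell$ and $\ell_0$ smooth. The part of $\ell$ that depends on $\nabla\eta$ is $\sigma|dz-d\eta|$, the length of a covector in the pulled-back Euclidean metric. Its Hessian in $\nabla\eta$ is positive definite.

Let $V$ be the space of admissible $w\in H^1(\Omega)$ with $\gamma w\in H^1(\Sigma)$. Test (1) with $W$ and use the first variation formula
$$\partial_\eta\mathcal F[\gamma w]=\int_{\Sigma(t)}(\sigma\mathcal H+G)\,W\cdot n+\sigma\int_{\Gamma(t)}(\cos\theta-\cos\theta_e)\,W\cdot m .$$
This gives the weak form: for a.e. $t$ and all $w\in V$,
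$$
\int_{\Omega(t)}\big[(\partial_tu+u\cdot\nabla u)\cdot W+2\mu\,\mathbb Du:\mathbb DW\big]+\beta\int_{S(t)}u\cdot W+\partial_\eta\mathcal F[\gamma w]+\int_{\Gamma(t)}\mathcal W\,(X\cdot m)\,\gamma w=0.\tag{6}
$$

A tuple $\mathbf y=(f_0,f,B,h)$ defines a functional on $V$ by
$$\mathbf y[w]=(f_0,w)_\Omega+\langle f,w\rangle+(B,\nabla\gamma w)_\Sigma+(h,\gamma w)_\Gamma .$$
We write $\mathbf y\equiv\mathbf y'$ when two tuples define the same functional. Let $\mathbb Y(I)$ be the space of tuples with
$$f_0\in\mathbb L(\Omega),\qquad f\in\mathbb H^{-1}(\Omega),\qquad B\in\mathbb H^{1/2}(\Sigma)\cap H^{1+2s}(I;H^0_k),\qquad h\in\mathbb H^0(\Gamma),$$
and let $\mathbb Y_\alpha=e^{\alpha t}\mathbb Y$.

Write $\tilde u=U\circ\Phi+Mv$, and let $j_S,j_\Gamma$ be the Jacobians of $\Phi$ on $S$ and $\Gamma$. By (5), equation (6) says $\mathcal N\equiv0$, where $\mathcal N$ is the tuple
$$
\begin{aligned}
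f_0&=JM^T\big\{\partial_t(Mv)+J^{-1}\big(v-(E\gamma v)\partial_z\big)\cdot\nabla(Mv)+(\nabla U\circ\Phi)\tilde u\big\},\\
\langle f,w\rangle&=\int_\Omega2\mu J\operatorname{sym}(\nabla\tilde u\,D\Phi^{-1})D\Phi^{-T}:\nabla(Mw)+\beta\int_Sj_S\,\tilde u\cdot Mw+\int_\Sigma\partial_\eta\ell\;\gamma w,\\
B&=\partial_{\nabla\eta}\ell,\\
h&=\partial_\eta\ell_0+j_\Gamma(X\cdot m)\,\mathcal W\big(\Phi,m,(U\circ\Phi)\cdot m+(X\cdot m)\gamma v\big).
\end{aligned}\tag{7}
$$
Let $\nu$ be the outer conormal of $\Sigma$. The boundary term of the first variation gives the pointwise identity
$$B\cdot\nu+h=j_\Gamma(X\cdot m)\big[\mathcal W-\sigma(\cos\theta_e-\cos\theta)\big]\quad\text{on }\Gamma.\tag{8}$$

**Smoothness of $\mathcal N$.** Time enters (7) explicitly only through $\Psi_t$. Replace $\Psi_t$ by $\Psi_{\vartheta(t)}$ and call the result $\mathcal N(\vartheta,\mathbf x)$. We claim that this map is smooth from a neighbourhood of $0$ in $H^{1+2s}(0,1)\times\mathbb X(0,1)$ to $\mathbb Y(0,1)$.

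* The functions $\vartheta$, $v$, $E\gamma v$, $E\eta$ and $\nabla E\eta$ lie in $\mathbb A(\Omega)$. By Lemma 1, so do $\Phi$, $D\Phi^{\pm1}$, $J^{\pm1}$, $M$ and $\tilde u$.
* The functions $\vartheta'$, $\partial_tv$, $\nabla(Mv)$ and $\partial_t\nabla E\eta=\nabla E\gamma v$ lie in $\mathbb L$. Hence $f_0\in\mathbb L$.
* The first term of $f$ has the form $M^T\nabla^*\mathcal T$ with $\mathcal T\in\mathbb H^0$, so it lies in $\mathbb H^{-1}$. The other two terms are adjoints of traces applied to elements of $\mathbb H^0$.
* $B$ is a smooth function of $(\vartheta,y,\eta,\nabla\eta)\in\mathbb A(\Sigma)$. Also $\partial_tB\in\mathbb L$, because $\partial_t\nabla\eta\in\mathbb L$.
* $h$ is a smooth function of $(\vartheta,y,\eta,\partial_\tau\eta,\gamma v)\in\mathbb A(\Gamma)$.

When $U=0$ there is no $\vartheta$, and we write $\mathcal N(\mathbf x)$. If $e^{\alpha t}$ is bounded on $I$, the same argument shows that $\mathcal N((0,\eta_\infty)+\mathbf x)-\mathcal N((0,\eta_\infty))\in\mathbb Y_\alpha$ depends smoothly on small $(\eta_\infty,\mathbf x)\in H^{3/2+s}_k\times\mathbb X_\alpha$.

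**Proposition 4.** *For a solution, $u$ is continuous and $\Sigma(t)$ is $C^1$, both up to the contact line. The kinematic condition and the contact law hold pointwise. For a.e. $t$ there is $p\in L^2(\Omega(t))$ such that $(u,p)\in H^2\times H^1$ locally in $\overline{\Omega(t)}\setminus\Gamma(t)$, and the other equations of (1) hold almost everywhere.*

*Proof.* Continuity follows from $\mathbf x\in C(\bar I;H^{1+s}_k\times H^{3/2+s}_k)$ and Lemma 1. Since $B(t)\in H^{1/2+s}$, Green's formula gives
$$\mathcal N[w]=(f_0,w)+\langle f,w\rangle-\langle\operatorname{div}B,\gamma w\rangle+(B\cdot\nu+h,\gamma w)_\Gamma .\tag{9}$$
The first three terms are continuous on $H^{1-s}(\Omega)$. Take $w=R\varphi_j$, where the smooth mean-zero functions $\varphi_j$ have a prescribed trace on $\Gamma$ and tend to $0$ in $H^{1/2-s}$. We get $B\cdot\nu+h=0$, which is the contact law by (8).

Now $\partial_\eta\ell-\operatorname{div}B=(\sigma\mathcal H+G)\circ\Phi$. So the remaining identity is the standard weak Stokes problem with the stress and slip conditions of (1), and with force $-(\partial_tu+u\cdot\nabla u)\in L^2$. It extends by density to all admissible $H^1$ test fields, and therefore has a pressure in $L^2$. Away from $\Gamma$ we have $\eta(t)\in H^{7/2}_{\rm loc}\subset C^2$. Local regularity for the Stokes system gives the rest. ∎

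**The linearization.** Let $L=\partial_{\mathbf x}\mathcal N$ at $\vartheta=0$, $\mathbf x=0$. From (7), $L=L_0+L_1$, where
$$L_0\mathbf x[w]=(\partial_tv,w)+a_1(v,w)+b_1(\eta,\gamma w),$$
$$a_1(v,w)=a(v,w)+(\kappa\,\gamma v,\gamma w)_\Gamma,\qquad b_1(\eta,\varphi)=b(\eta,\varphi)+(c_1\partial_\tau\eta+c_0\eta,\varphi)_\Gamma .$$
The coefficients $\kappa>0$, $c_0$ and $c_1$ are smooth and real. The form $b_1$ is bounded on $H^1(\Sigma)$. Integration by parts along $\Gamma$ gives, for complex $\eta$,
$$\operatorname{Re}b_1(\eta,\eta)\ge c\|\eta\|_1^2-C\|\eta\|_0^2,\qquad|\operatorname{Im}b_1(\eta,\eta)|\le C\|\eta\|_{H^{1/2}(\Gamma)}^2.\tag{10}$$

The remainder $L_1\mathbf x=(f_0,f,0,0)$ collects the bulk and wall terms that contain $U$. It satisfies
$$\|f_0\|_{H^0_k}\lesssim\|v\|_{H^0_k}+\|\eta\|_{H^1_k},\qquad\|f\|_{H^{s-1}_k}\lesssim\|\eta\|_{H^{5/4}_k}.\tag{11}$$
Indeed, the only term with second derivatives of $E\eta$ is $\int2\mu\,\mathbb DU:\nabla(M'w)$, where $M'$ is the linearization of $M$. Integrate it by parts onto the smooth field $U$. All terms of $f$ then involve only $E\eta$, $\nabla E\eta\in H^{3/4}_k$ and their traces.

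At an equilibrium with $U=0$ we have $L_1=0$ and $b_1=b$.

## 4. The resolvent estimate

Let $\lambda\in\mathbb C\setminus\{0\}$ and $\Lambda=1+|\lambda|$. For $v\in V$ put $\eta=\lambda^{-1}\gamma v$. The Laplace transform of $L_0$ is the sesquilinear form
$$\mathfrak B_\lambda(v,w)=\lambda(v,w)+a_1(v,w)+b_1(\eta,\gamma w).$$
It is bounded, uniformly for $|\lambda|\ge1$, in the norm
$$[v]^2=\Lambda\|v\|_0^2+\|v\|_1^2+\Lambda\|\eta\|_1^2+\|\gamma v\|_{L^2(\Gamma)}^2 .$$
Let $[\,\cdot\,]_*$ be the dual norm.

Let $Z$ be a tangent field on $\Omega$, with flow $\phi_\epsilon$. The Piola pullback
$$P_\epsilon v=\det(D\phi_\epsilon)\,D\phi_\epsilon^{-1}\,(v\circ\phi_\epsilon)$$
preserves $V$. It acts on $\gamma v$ and on $\eta$ by composition with $\phi_\epsilon$ times the surface Jacobian. After a change of variables, $\mathfrak B^\epsilon_\lambda(v,w):=\mathfrak B_\lambda(P_{-\epsilon}v,P_{-\epsilon}w)$ is a sum of terms of the types
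$$
\lambda\!\int_\Omega v\,\bar w,\quad
\int_\Omega(v,\nabla v)\,\overline{(w,\nabla w)},\quad
\int_Sv\,\bar w,\quad
\int_\Sigma(\eta,\nabla\eta)\,\overline{(\gamma w,\nabla\gamma w)},\quad
\int_\Gamma(\gamma v,\eta,\partial_\tau\eta)\,\overline{\gamma w}.\tag{12}
$$
Their coefficients are smooth in position and in $\epsilon$, and independent of $\lambda$. In particular $|(\mathfrak B^\epsilon_\lambda-\mathfrak B_\lambda)(v,w)|\lesssim|\epsilon|\,[v][w]$.

**Lemma 5 (energy estimate).** *For $\operatorname{Re}\lambda\ge-1$ and $|\lambda|$ large, $\mathfrak B_\lambda:V\to V^*$ is invertible, and $[v]\lesssim[\mathfrak B_\lambda v]_*$ uniformly in $\lambda$.*

*Proof.* Shifting $\lambda$ by $1$ changes the form by $O(\Lambda^{-1})$ in norm. So does adding a multiple of the $L^2(\Sigma)$ product to $b_1$. We may therefore assume that $\operatorname{Re}\lambda\ge0$ and that $\operatorname{Re}b_1$ is coercive. Put $F=\mathfrak B_\lambda v$, and note that
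$$\mathfrak B_\lambda(v,v)=\lambda\|v\|_0^2+a_1(v,v)+\bar\lambda\,b_1(\eta,\eta).\tag{13}$$

*Step 1: the dissipation controls the whole norm.* Let $Q$ be the spectral projection of the Neumann Laplacian of $\Sigma$ onto the eigenvalues above $\Lambda^2$. Then
$$\|Q\gamma v\|_0\lesssim\Lambda^{-1/2}\|v\|_1,\qquad\|(1-Q)\gamma v\|_1\lesssim\Lambda^{1/2}\|v\|_1 .$$
Take $w=RQ\gamma v$. Lemma 2 gives $\Lambda^{1/2}\|w\|_0+\|w\|_1\lesssim\|v\|_1$. Also
$$\|Q\gamma v\|^2_{L^2(\Gamma)}\lesssim\|Q\gamma v\|_0\|Q\gamma v\|_1\lesssim[v]^2,$$
so $[w]\lesssim[v]$. Testing the equation with $w$ gives
$$|b_1(\eta,Q\gamma v)|\lesssim\big([F]_*+a_1(v,v)^{1/2}\big)[v].$$
The same bound holds for $b_1(\eta,(1-Q)\gamma v)$ by the boundedness of $b_1$. Adding the two bounds $\Lambda|b_1(\eta,\eta)|$, and then (13) bounds $\Lambda\|v\|_0^2$. Hence
$$[v]\lesssim[F]_*+a_1(v,v)^{1/2}.$$
The real part of (13), together with (10), gives $a_1(v,v)\lesssim[F]_*[v]+\Lambda\|\eta\|^2_{H^{1/2}(\Gamma)}$. Therefore
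$$[v]^2\lesssim[F]_*^2+\Lambda\|\eta\|^2_{H^{1/2}(\Gamma)}.\tag{14}$$

*Step 2: transport along the contact line.* The last term of (14) comes from $c_1\partial_\tau\eta$. It is of top order and is not small for large data. We control it by finite differences.

Multiply (13) by $\lambda/|\lambda|$ and take real parts. For every element of $V$ this gives
$$\Lambda\|\eta\|_1^2\lesssim|\mathfrak B_\lambda(v,v)|+\Lambda\|v\|_0^2.\tag{15}$$
Choose $Z$ equal to $\partial_\tau$ on $\Gamma$, and put $v_\epsilon=P_\epsilon v-v$. Then
$$[v_\epsilon]\lesssim[v],\qquad\|v_\epsilon\|_0\lesssim\epsilon\|v\|_1,\qquad[\mathfrak B_\lambda v_\epsilon]_*\lesssim[F]_*+\epsilon[v].$$
Apply (15) to $v_\epsilon$ for $0<\epsilon\le\epsilon_0:=\Lambda^{-2/3}$, and take the trace on $\Gamma$. The surface Jacobian contributes only $O(\epsilon^2[v]^2)$. Since $\epsilon+\Lambda\epsilon^2\lesssim\Lambda^{-1/3}$, we obtain
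$$\Lambda\|\eta(\cdot+\epsilon)-\eta\|^2_{H^{1/2}(\Gamma)}\lesssim[F]_*[v]+\Lambda^{-1/3}[v]^2 .$$
Averaging over $\epsilon\in(0,\epsilon_0)$ controls the Fourier modes of $\eta|_\Gamma$ of frequency above $\epsilon_0^{-1}$. The other modes contribute at most
$$C\Lambda\epsilon_0^{-1}\|\eta\|^2_{L^2(\Gamma)}\lesssim\Lambda^{-1/3}\|\gamma v\|^2_{L^2(\Gamma)}\le\Lambda^{-1/3}[v]^2 .$$
For large $\Lambda$, (14) now gives $[v]\lesssim[F]_*$.

For large real $\lambda$ the form is coercive, hence invertible. The method of continuity extends invertibility to the whole region. ∎

Next define
$$
\begin{aligned}
\|(v,\eta)\|_{X_\lambda^k}&=\Lambda^{s+\frac12}\big(\|v\|_{H^0_k}+\|\eta\|_{H^1_k}\big)+\sum_{r\in\{0,s\}}\Lambda^{s-r}\big(\|v\|_{H^{1+r}_k}+\|\eta\|_{H^{3/2+r}_k}+\|\gamma v\|_{H^r_k(\Gamma)}\big),\\
\|\mathbf y\|_{Y_\lambda^k}&=\Lambda^{s-\frac12}\|f_0\|_{H^0_k}+\Lambda^{s+\frac12}\|B\|_{H^0_k}+\sum_{r\in\{0,s\}}\Lambda^{s-r}\big(\|f\|_{H^{r-1}_k}+\|B\|_{H^{1/2+r}_k}+\|h\|_{H^r_k}\big).
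\end{aligned}
$$
After multiplication by $\Lambda^{1/2+s}$, these are the Laplace transforms of the norms of $\mathbb X$ and $\mathbb Y$.

**Lemma 6 (regularity).** *Suppose that $|\lambda|\ge c>0$ and that $\mathfrak B_\lambda$ is invertible with $[v]\le C_0[\mathfrak B_\lambda v]_*$. Then the solution of $\mathfrak B_\lambda(v,\cdot)=\mathbf y[\,\cdot\,]$ satisfies*
$$\|(v,\eta)\|_{X^k_\lambda}\le C\|\mathbf y\|_{Y^k_\lambda}\tag{16}$$
*for every $k\ge0$. The constant depends on $\lambda$ only through $c$ and $C_0$.*

*Proof.* First let $k=0$, and put $\mathsf M=\Lambda^{-s}\|\mathbf y\|_{Y^0_\lambda}$. Then $[\mathbf y]_*\lesssim\mathsf M$, so $[v]\lesssim\mathsf M$. Interpolating between $\|\gamma v\|_{1/2}\lesssim\mathsf M$ and $\|\gamma v\|_1\lesssim\Lambda^{1/2}\mathsf M$ gives
$$\|\gamma v\|_{H^s(\Gamma)}\lesssim\|\gamma v\|_{1/2+s}\lesssim\Lambda^s\mathsf M .$$

*The velocity.* Put $f_\lambda=f_0-\lambda v$, so that $\|f_\lambda\|_0\lesssim\Lambda^{1/2}\mathsf M$. For $w\in K^1$ the equation reads
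$$a(v,w)=\langle f,w\rangle+(f_\lambda,w).$$
Thus $f_\lambda$ has norm $O(\mathsf M)$ as a functional on $K^1$. By interpolation with $K^0$, its norm on $K^{1-s}$ is $O(\Lambda^{s/2}\mathsf M)$. Lemma 3, applied to $v-R\gamma v\in K^1$, gives $\|v\|_{1+s}\lesssim\Lambda^s\mathsf M$.

*The surface.* Let $b_2=b_1+C(\cdot,\cdot)_\Sigma$ be coercive. It is the form of a regular oblique derivative problem on the smooth surface $\Sigma$. If
$$b_2(\zeta,\varphi)=\langle F',\varphi\rangle+(B',\nabla\varphi)+\langle h',\varphi\rangle_\Gamma\quad\text{for all }\varphi\in H^1(\Sigma),$$
then
$$\|\zeta\|_{3/2+r}\lesssim\|F'\|_{r-1/2}+\|B'\|_{r+1/2}+\|h'\|_{H^r(\Gamma)},\qquad|r|\le\tfrac12.\tag{17}$$
The endpoint $r=-\frac12$ is Lax–Milgram, the endpoint $r=\frac12$ is $H^2$ regularity, and the rest is interpolation.

Test the equation with $R\varphi^\circ$, where $\varphi^\circ$ is $\varphi$ minus its mean:
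$$b_2(\eta,\varphi)=(f_\lambda,R\varphi^\circ)+\langle f,R\varphi^\circ\rangle-a(v,R\varphi^\circ)+(B,\nabla\varphi)+(h-\kappa\gamma v,\varphi)_\Gamma+O(\mathsf M\|\varphi\|_0).$$
Write $\eta=\eta_1+\eta_2$, where $\eta_2$ is produced by the first term on the right. The operator $R$ is bounded $L^2\to L^2$ and $H^{1/2-r}\to H^{1-r}$. So (17) gives
$$\|\eta_2\|_2\lesssim\Lambda^{1/2}\mathsf M,\qquad\|\eta_1\|_{3/2+r}\lesssim\Lambda^r\mathsf M\quad(r=0,s).$$
Extend these functions to a closed surface and split $\eta$ at frequency $\Lambda$:
$$\|\eta\|_{3/2+r}\lesssim\Lambda^{1/2+r}\|\eta\|_1+\|\eta_1\|_{3/2+r}+\Lambda^{r-1/2}\|\eta_2\|_2\lesssim\Lambda^r\mathsf M .$$
This proves (16) for $k=0$.

*Tangent derivatives.* Assume (16) for some $k$, and let $\mathbf y\in Y^{k+1}_\lambda$. Let $Z$ be any tangent field. Changing variables, we write $\mathbf y[P_{-\epsilon}w]=\mathbf y^\epsilon[w]$, where $\|\mathbf y^\epsilon-\mathbf y\|_{Y^k_\lambda}\lesssim|\epsilon|\,\|\mathbf y\|_{Y^{k+1}_\lambda}$. Then
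$$\mathfrak B_\lambda(P_\epsilon v-v,w)=(\mathbf y^\epsilon-\mathbf y)[w]-(\mathfrak B^\epsilon_\lambda-\mathfrak B_\lambda)(P_\epsilon v,w).$$
Each term in (12) defines a map $X^k_\lambda\to Y^k_\lambda$ that is bounded uniformly in $\lambda$. So the right side is $O(|\epsilon|\,\|\mathbf y\|_{Y^{k+1}_\lambda})$ in $Y^k_\lambda$. By (16), the difference quotients of $(v,\eta)$ along $Z$ are bounded in $X^k_\lambda$. This is (16) for $k+1$. ∎

By (11) and $\|\eta\|_{5/4}^2\lesssim\|\eta\|_1\|\eta\|_{3/2}$, the operator $L_1:X^k_\lambda\to Y^k_\lambda$ has norm $O(\Lambda^{-1/4})$. A Neumann series now shows that, for $\operatorname{Re}\lambda$ large, the resolvent problem for the full operator $L$ has a unique solution in $X^k_\lambda$. This solution is holomorphic in $\lambda$ and satisfies (16).

## 5. The linear evolution

A left subscript $0$ means that $(v,\eta)$, respectively $(f,B,h)$, vanish at $t=0$. Since $2s<\frac12$, such elements extend boundedly by zero to $t<0$.

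Elements of $\mathbb Y$ extend past a right endpoint by reflection and cut-off in time. So do elements of ${}_0\mathbb X$: apply these operations to $\int_0^tv$, which preserves the relation $\partial_t\eta=\gamma v$.

**Proposition 7.**

*(a) There is a bounded operator $\mathcal S:{}_0\mathbb Y(0,1)\to{}_0\mathbb X(0,1)$ with $L\mathcal S\mathbf y\equiv\mathbf y$. If $\mathbf x\in{}_0\mathbb X(0,T)$ and $L\mathbf x\equiv0$, then $\mathbf x=0$.*

*(b) Let $\Omega$ be normally stable. For some $\omega>0$ there is such an operator ${}_0\mathbb Y_{-\omega}(0,\infty)\to{}_0\mathbb X^N$. Here ${}_0\mathbb X^N$ consists of the pairs $\mathbf x$ with $\mathbf x(0)=0$ and $\mathbf x-(0,\xi)\in\mathbb X_{-\omega}(0,\infty)$ for some $\xi=\xi(\mathbf x)\in N$, with the sum norm.*

*(c) Under the hypothesis of Theorem C there are $\lambda_*>0$ and a real solution $\mathbf x_*=e^{\lambda_*t}(v_*,\eta_*)$ of $L\mathbf x_*\equiv0$, with $(v_*,\eta_*)\in X^k_1$ and $\gamma v_*=\lambda_*\eta_*\neq0$. For each $\alpha>\lambda_*$ there is a bounded $\mathcal S:\mathbb Y_\alpha(-\infty,0)\to\mathbb X_\alpha(-\infty,0)$ with $L\mathcal S\mathbf y\equiv\mathbf y$.*

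By the uniqueness statement, in (a) and (b) we have $\mathcal SL=\mathrm{Id}$. Moreover $\mathcal S$ is *causal*: $\mathcal S\mathbf y=0$ on $(0,T)$ if and only if $\mathbf y\equiv0$ there.

*Proof.* (a) Extend $\mathbf y$ with compact support and solve the resolvent problem on a half-plane $\operatorname{Re}\lambda\ge\alpha$, with $\alpha$ large. Estimate (16) and the Plancherel and Paley–Wiener theorems give a solution in $\mathbb X_\alpha(\mathbb R)$ supported in $t\ge0$.

For uniqueness, extend $\mathbf x$ with compact support. Replacing the tuple $L\mathbf x$ by zero for $t<T$ does not change its functional. So (16) gives $\|\hat{\mathbf x}(\lambda)\|\lesssim\Lambda^Ce^{-T\operatorname{Re}\lambda}$ on the half-plane. Hence $\mathbf x=0$ for $t<T$.

In (b) and (c), $b_1=b$ is Hermitian and $L_1=0$. Let $\operatorname{Re}\lambda\ge0$ and $\lambda\ne0$. The form $e^{i\arg\lambda/2}\mathfrak B_\lambda$ is coercive on $V$ up to a compact term, so $\mathfrak B_\lambda$ is Fredholm of index zero. If $\mathfrak B_\lambda v=0$, then (13) gives
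$$\operatorname{Re}\lambda\,\big(\|v\|_0^2+b(\eta,\eta)\big)+a_1(v,v)=0,\qquad\operatorname{Im}\lambda\,\big(\|v\|_0^2-b(\eta,\eta)\big)=0.\tag{18}$$

(b) Since $b\ge0$ and $\eta$ has mean zero, (18) shows that $\mathfrak B_\lambda$ is invertible for all these $\lambda$.

It remains to study $\lambda=0$. Let $\Pi$ be the $L^2$-orthogonal projection of $H^1_\diamond$ onto the complement $N^\perp$ of $N$. The form $b$ is coercive on $N^\perp$. With $\zeta=\Pi\eta$, the resolvent problem is the case $\psi=0$ of the system
$$\lambda(v,w)+a_1(v,w)+b(\zeta,\gamma w)=F(w),\qquad\Pi\gamma v-\lambda\zeta=\psi,$$
for $(v,\zeta)\in V\times N^\perp$.

At $\lambda=0$ this system is uniquely solvable for all $(F,\psi)\in V^*\times N^\perp$. Indeed, subtracting $R\psi$ reduces to $\psi=0$. On $V_0=\{v\in V:\Pi\gamma v=0\}$ the form $a_1$ is coercive in the norm of $V$, since $N$ is finite dimensional. This determines $v$. The functional $F-a_1(v,\cdot)$ then depends only on $\Pi\gamma w$, and the coercivity of $b$ determines $\zeta$.

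Hence $(v,\Pi\eta)$ is holomorphic near $\lambda=0$. By Lemma 5 and compactness, $\mathfrak B_\lambda$ is invertible on $\{\operatorname{Re}\lambda\ge-2\omega\}\setminus\{0\}$ for some $\omega>0$. Lemma 6 bounds $(v,\Pi\eta)$ in $X^k_\lambda$ uniformly outside a small disc about $0$. Cauchy's formula extends the bound to the disc.

As in (a), the inverse transforms of $v$ and $\Pi\eta$ vanish for $t<0$ and have finite $\mathbb X_{-\omega}$ norms. Finally, the finite-dimensional part $(1-\Pi)\eta(t)=\int_0^t(1-\Pi)\gamma v$ converges to some $\xi\in N$, with the same weighted bounds on the remainder.

(c) For real $\lambda>0$, the form
$$\mathfrak B_\lambda(v,v)=\lambda\|v\|_0^2+a_1(v,v)+\lambda^{-1}b(\gamma v,\gamma v)$$
is Hermitian. It is coercive for large $\lambda$, and negative at $v=R\varphi$ for small $\lambda$. So there is a largest $\lambda_*>0$ at which it is not invertible. By (18), there is no kernel at non-real $\lambda$ with $\operatorname{Re}\lambda\ge0$. Lemmas 5 and 6 therefore give (16) uniformly on $\operatorname{Re}\lambda\ge\alpha$, and Plancherel's theorem gives $\mathcal S$.

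By the analytic Fredholm theorem, $\mathfrak B_\lambda^{-1}$ has a pole at $\lambda_*$. Its leading Laurent coefficient maps into the kernel of $\mathfrak B_{\lambda_*}$. It is nonzero on some real $f_0\in C_c^\infty(\Omega)$, because such functionals span a dense subspace of $V^*$. Let $v_*$ be the image of this $f_0$. Cauchy's formula and Lemma 6 give the regularity of $(v_*,\eta_*)$, and (18) shows that $\eta_*\ne0$. ∎

## 6. The nonlinear problem

### 6.1 Initial data

**Lemma 8.** *(a) There is a linear map $v_0\mapsto Y_0$, with $Y_0(0)=0$ and $\partial_tY_0(0)=v_0$, such that $\mathbf x^\sharp(\mathbf d)=(\partial_tY_0,\ \eta_0+\gamma Y_0)$ is bounded from $\mathbb I$ to $\mathbb X(0,1)$.*

*(b) There is a bounded linear map $\mathcal J:H^{\delta-1}_k(\Omega)\to{}_0\mathbb Y(0,1)$ with $(\mathcal J\phi)(t)[w]=\langle\phi,w\rangle$ for $t>0$.*

*Proof.* (a) Decompose $\gamma v_0=\sum\varphi_j$ by Lemma 2(c). Put
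$$\zeta=\sum_jte^{-2^jt}\varphi_j,\qquad Y_0=t\,(v_0-R\gamma v_0)+R\zeta .$$
We have $\|te^{-2^jt}\|_{H^\varsigma(0,1)}\lesssim2^{j(\varsigma-3/2)}$ for $\varsigma\ge0$. So $\zeta\in H^\varsigma(0,1;H^r_k)$ whenever $0\le r\le2$ and $\varsigma+r<2+\delta$.

The norm of $\mathbb X$ requires $(\varsigma,r)=(\frac12+2s,\frac32+s)$, $(1+2s,1)$, $(\frac32+2s,\frac12+s)$ and $(2+2s,0)$. In each case $\varsigma+r\le2+3s<2+\delta$.

(b) Decompose $\phi=\sum\phi_j$. Put $\psi=\sum_je^{-4^jt}\phi_j$ and $\mathcal J\phi=(\psi,\phi-\psi,0,0)$. Since $\|e^{-4^jt}\|_{H^\varsigma(0,1)}\lesssim4^{j(\varsigma-1/2)}$, we have
$$\|\psi\|_{H^{2s}(0,1;H^0_k)}+\|\psi\|_{H^{1/2+2s}(0,1;H^{s-1}_k)}\lesssim\sum_j2^{j(5s-\delta)}\|\phi\|\lesssim\|\phi\|.$$
Finally $\psi(0)=\phi$. ∎

The initial values $f^0,B^0,h^0$ of the last three components of $\mathcal N$ depend only on $\mathbf d$. By Lemma 1(a) with $e=\delta$, they are smooth functions of small $\mathbf d\in\mathbb I$, with values in $H^{\delta-1}_k\times H^{1/2+\delta}_k\times H^\delta_k$. Set
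$$\mathcal N^0(\mathbf d)=(U\cdot\nabla U,\ f^0,\ B^0,\ h^0),\qquad\phi(\mathbf d)=U\cdot\nabla U+f^0-\gamma^*\operatorname{div}B^0\in H^{\delta-1}_k(\Omega).$$
By (8) and (9),
$$\mathcal N^0(\mathbf d)\equiv\mathcal J\phi(\mathbf d)\quad\text{if $\mathbf d$ is compatible.}\tag{19}$$

### 6.2 Existence in Theorem A

Let $\mathbf x\in{}_0\mathbb X(0,1)$, $\mathbf y\in{}_0\mathbb Y(0,1)$, and $\vartheta\in H^{1+2s}(0,1)$ with $\vartheta(0)=0$. Define
$$\mathcal G(\mathbf x;\mathbf d,\vartheta,\mathbf y)=\mathcal S\big[\mathcal N(\vartheta,\mathbf x^\sharp(\mathbf d)+\mathbf x)-\mathcal N^0(\mathbf d)+\mathbf y\big].$$
The bracket lies in ${}_0\mathbb Y$. The map $\mathcal G$ is smooth and vanishes at the origin, where $\partial_{\mathbf x}\mathcal G=\mathcal SL=\mathrm{Id}$. By the implicit function theorem, $\mathcal G=0$ has a small solution $\mathbf x$ that depends smoothly on small $(\mathbf d,\vartheta,\mathbf y)$.

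Choose
$$\vartheta=\min(t,T),\qquad\mathbf y=\mathcal J\phi(\mathbf d)-\big(\mathcal J\phi(0)\big)(\cdot-T),$$
with extension by zero to negative times. As $T\to0$ we have $\vartheta\to0$ in $H^{1+2s}$, because $2s<\frac12$. As $(T,\mathbf d)\to0$ we have $\mathbf y\to0$ in $\mathbb Y$, by the continuity of translations. Fix $T$ small.

On $(0,T)$ we have $\vartheta=t$, and $\mathbf y\equiv\mathcal N^0(\mathbf d)$ by (19). Hence $\mathbf x^\sharp+\mathbf x$ satisfies (6) on $(0,T)$. Since $E\eta$ is small in $C^1$, the map $\Phi$ is a diffeomorphism. The datum $(\Omega,u_0)$ corresponds to $\mathbf d=0$. ∎

### 6.3 Existence in Theorem B

Let $\chi\in C_c^\infty([0,1))$ equal $1$ near $0$. For small $\mathbf x\in{}_0\mathbb X^N$ let $\xi=\xi(\mathbf x)$, and put
$$Y=\chi Y_0+(1-\chi)R(\eta_\xi-\xi-\eta_0),\qquad\tilde{\mathbf x}=\mathbf x+(\partial_tY,\ \eta_0+\gamma Y).$$
Then $\tilde{\mathbf x}(0)=\mathbf d$ and $\tilde{\mathbf x}-(0,\eta_\xi)\in\mathbb X_{-\omega}$. Define
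$$\mathcal G(\mathbf x;\mathbf d)=\mathcal S\big[\mathcal N(\tilde{\mathbf x})-\chi\,\mathcal N^0(\mathbf d)+\chi\,\mathcal J\phi(\mathbf d)-(1-\chi)\,\mathcal N((0,\eta_\xi))\big].$$
By Section 3, the bracket is a smooth map into ${}_0\mathbb Y_{-\omega}(0,\infty)$.

Each $\Omega_{\eta_\xi}$ is an equilibrium, so the last tuple defines the zero functional for every $\xi$. For compatible $\mathbf d$, including $\mathbf d=0$, (19) then shows that the bracket is $\equiv\mathcal N(\tilde{\mathbf x})$. Since $\eta_\xi-\xi=O(|\xi|^2)$, it follows that $\mathcal G(0;0)=0$ and $\partial_{\mathbf x}\mathcal G(0;0)=\mathrm{Id}$.

The implicit function theorem gives a zero $\mathbf x$ of $\mathcal G$ with $\|\mathbf x\|\lesssim\|\mathbf d\|$. Then $\tilde{\mathbf x}$ is a global solution with the stated bound. The pointwise decay follows from Lemma 1. ∎

### 6.4 Uniqueness in Theorems A and B

Let $\mathbf x_1$ be the solution just constructed. Let $\mathbf x_2\in\mathbb X(0,T')$ be another solution with the same data. Suppose they agree on $[0,t_1]$, where $0\le t_1<T'$. It suffices to show that they agree slightly longer. In Theorem B the equation is autonomous, and we translate time so that $t_1=0$.

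In both cases $\mathbf x_1$ and $\vartheta$ are defined and small on $(0,1)$. After shrinking the neighbourhoods above if necessary,
$$\mathcal K\mathbf e=\mathbf e-\mathcal S\big[\mathcal N(\vartheta,\mathbf x_1+\mathbf e)-\mathcal N(\vartheta,\mathbf x_1)\big]$$
is a contraction of a small ball in ${}_0\mathbb X(0,1)$, with fixed point $0$.

Extend or restrict $\mathbf x_2-\mathbf x_1$ to $\mathbf e_0\in{}_0\mathbb X(0,1)$, and put $\mathbf e=\mathbf e_0-\mathbf e_0(\cdot-\epsilon)$. For small $\epsilon$, the element $\mathbf e$ lies in the ball. It equals $\mathbf x_2-\mathbf x_1$ on $(0,t_1+\epsilon)$. By causality, $\mathcal K^j\mathbf e=\mathbf e$ on that interval for every $j$. Since $\mathcal K^j\mathbf e\to0$, the two solutions agree there. ∎

### 6.5 Proof of Theorem C

Work on $(-\infty,0)$ with $\alpha=\frac32\lambda_*$. Then $\mathbf x_*\in\mathbb X_{\alpha/2}$ and $\mathbb X_\alpha\subset\mathbb X_{\alpha/2}$. Put $\mathcal Q(\mathbf x)=\mathcal N(\mathbf x)-\mathcal N(0)-L\mathbf x$.

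The second derivative of $\mathcal N$ is a sum of products in which each increment occurs once, and weights multiply. So Lemma 1 gives, for small arguments,
$$\|\mathcal Q(\mathbf x)-\mathcal Q(\mathbf x')\|_{\mathbb Y_\alpha}\lesssim\big(\|\mathbf x\|_{\mathbb X_{\alpha/2}}+\|\mathbf x'\|_{\mathbb X_{\alpha/2}}\big)\|\mathbf x-\mathbf x'\|_{\mathbb X_{\alpha/2}} .$$
For small $\epsilon>0$, the map $\mathbf e\mapsto-\mathcal S\mathcal Q(\epsilon\mathbf x_*+\mathbf e)$ is therefore a contraction of a ball of radius $C\epsilon^2$ in $\mathbb X_\alpha$. Let $\mathbf e$ be its fixed point.

Since $\mathcal N(0)\equiv0$, the pair $\epsilon\mathbf x_*+\mathbf e$ is a solution. It decays exponentially as $t\to-\infty$, so the conserved quantity $\int\eta$ is zero. Finally $\eta(0)=\epsilon\eta_*+O(\epsilon^2)\neq0$. ∎

## 7. Proof of Corollary D

**Vessels.** Let $\Sigma$ be the graph of $\zeta$ over the cross-section, and use the vertical collar. Then $\eta$ is a fixed positive function times the vertical displacement $\tilde\eta$. The wetting energy is linear in $\tilde\eta$, so
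$$b(\eta,\eta)\ge\int\frac{\sigma|\nabla\tilde\eta|^2}{(1+|\nabla\zeta|^2)^{3/2}}+g\tilde\eta^2 .$$
This is positive definite on perturbations of mean zero. The contact law of [GTY] is written in terms of the vertical speed $(u\cdot m)/m_3$. Since $m_3>0$, it has the form in (1).

**Sessile drops.** The free surface is a surface of revolution with positive principal curvatures [Fi, Chapter 3]. For $g=0$ it is a spherical cap. Let $\rho$ be the distance to the axis, $\phi$ the azimuth, and $\psi\in[0,\theta_e]$ the angle between $n$ and $e_3$. A prime denotes the arclength derivative along a meridian, starting at the apex.

Use a rotationally symmetric collar. Then $b(\varphi,\varphi)$ is $\sigma\int_\Sigma|\nabla\varphi|^2$ plus rotationally symmetric terms of order zero on $\Sigma$ and $\Gamma$. So $b$ splits into Fourier modes in $\phi$.

Horizontal translations give a smooth family of equilibria. Its tangent vectors are $\sin\psi\cos\phi$ and $\sin\psi\sin\phi$, and they lie in $N$. We show that $b\ge0$ and that these two functions span $N$. It suffices to consider smooth $\varphi$.

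*Modes $j\ge1$.* The function $\sin\psi$ is positive off the apex. It solves the Jacobi equation and the boundary condition of mode $1$. For $\varphi=f\cos j\phi$ or $\varphi=f\sin j\phi$, integration by parts therefore gives
$$b(\varphi,\varphi)=\frac\sigma2\int_\Sigma\Big[\sin^2\psi\,\Big|\Big(\frac f{\sin\psi}\Big)'\Big|^2+\frac{j^2-1}{\rho^2}f^2\Big].$$
This is nonnegative, and it vanishes only on the translations.

*Mode $0$.* Describe a convex drop of revolution by the area $A(q)$ of the horizontal section that has volume $q$ above it. The height of that section is $\int_q^{|\Omega|}A^{-1}$. In this variable,
$$\mathcal F=\int_0^{|\Omega|}e(q,A,A_q)\,dq-\sigma\cos\theta_e\,A(|\Omega|),\qquad e=\sigma\sqrt{\frac{4\pi}A+A_q^2}+\frac{gq}A .$$
The Hessian of $e$ in $(A,A_q)$ is positive definite, because $A^{-1/2}$ and $A^{-1}$ have positive second derivatives.

At the equilibrium, $\partial_{A_q}e=\sigma\cos\psi$. The Euler–Lagrange equation of $e$ reads
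$$\sigma\mathcal HA=2\pi\sigma\rho\sin\psi+gq .$$
It holds because both sides vanish at the apex and have the same derivative. This follows from $\sigma\mathcal H'=g\sin\psi$, $(\rho\sin\psi)'=\rho\mathcal H\cos\psi$ and $q'=A\sin\psi$.

Let $\varphi$ be smooth, axisymmetric and of mean zero. For small $\epsilon$, the domain $\Omega_{\epsilon\varphi}$ is a convex drop of volume $|\Omega|$, described by a function $A_\epsilon$ with $A_\epsilon(0)=0$. By the Euler–Lagrange equation and Young's law, the term linear in $A_\epsilon-A$ in the energy vanishes. Hence $\mathcal F(\Omega_{\epsilon\varphi})-\mathcal F(\Omega)$ is the integral of the nonnegative Taylor remainder of $e$.

With $\dot A=\partial_\epsilon A_\epsilon|_{\epsilon=0}$, Fatou's lemma gives
$$b(\varphi,\varphi)\ge\int_0^{|\Omega|}D^2e\,\big[(\dot A,\dot A_q),(\dot A,\dot A_q)\big]\,dq\ \ge0 .$$
If $b(\varphi,\varphi)=0$, then $\dot A=0$. The radius and the height of every section are then stationary, so $\varphi=0$. The drop is therefore normally stable. ∎
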